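\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}

\title{A short proof of a theorem of Liu and Sawhney on unit fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liu and Sawhney showed that a set $A\subseteq[1,N]$ whose reciprocals sum to at least $(\log N)^{4/5+\eps}$ has a subset whose reciprocals sum to exactly $1$. We give a short proof of this theorem, with the exponent $1/2$ in place of $4/5$, which quotes nothing beyond Mertens' estimates. One further page lowers the threshold to $O((\log\log N)^7)$.
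\end{abstract}

\maketitle

\section{Introduction}
Erd\H{o}s and Graham \cite{EG} asked how large a set of integers can be if none of its subsets $B$ satisfies
\[\sum_{n\in B}\frac1n=1.\]
Croot \cite{Cro} settled the coloring form of their question, and Bloom \cite{Blo} the density form. Let $\lambda(N)$ be the largest reciprocal sum of a set of integers $A\subseteq[1,N]$ with no such subset. Bloom obtained $\lambda(N)\ll(\log N)(\log\log\log N)/\log\log N$, and Liu and Sawhney \cite[Theorem~1.1]{LS} improved this to $\lambda(N)\le(\log N)^{4/5+o(1)}$. In the other direction, a construction of Pomerance, recorded in \cite{Blo}, gives $\lambda(N)\gg(\log\log N)^2$.

The purpose of this paper is to give a simpler proof of the theorem of Liu and Sawhney. The proof also yields a smaller exponent.

\begin{theorem}\label{thm:main}
For large $N$ we have $\lambda(N)\ll(\log N)^{1/2}(\log\log N)^5$. In particular, if $\eps>0$ and $N$ is large enough, then every set of integers $A\subseteq[1,N]$ with $\sum_{n\in A}1/n\ge(\log N)^{4/5+\eps}$ has a subset with reciprocal sum $1$.
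\end{theorem}

Bloom suggested that $\lambda(N)\le(\log N)^{o(1)}$, and this is posed as an open problem in \cite[Section~1.2]{LS}. A short addition to our argument proves it.

\begin{theorem}\label{thm:loglog}
For large $N$ we have $\lambda(N)\ll(\log\log N)^7$.
\end{theorem}

Sections~\ref{sec:prelim}--\ref{sec:main} contain the whole proof of Theorem~\ref{thm:main}. Section~\ref{sec:loglog} is needed only for Theorem~\ref{thm:loglog}.

\subsection{Previous work}
We use the Fourier method of Croot \cite{Cro}, as developed in \cite{Blo,LS}. Its central task is to show that, near any frequency with a large Fourier coefficient, a single integer is divisible by nearly all of the relevant prime powers $q$. The earlier proofs construct a multiple of each $q$ near the frequency and then argue that these multiples coincide.

The closest work is \cite{LS}, which contains the only proof of a power saving known to us. There each multiple is constructed by a pigeonhole argument together with the fundamental lemma of sieve theory \cite[Lemma~5.1]{LS}. Two multiples are then compared by selecting a dyadic scale for each and sieving again to find common prime factors \cite[Proposition~5.2]{LS}. This requires balancing seven parameters.

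Several of our ingredients come from these papers. Measuring an integer by the reciprocal sum of its prime power divisors, and noting that nearby integers share little of this sum, are ideas of Croot (see \cite[Lemma~2]{Cro}). From Bloom we take the accounting of the minor arcs one prime power at a time, the count \eqref{eq:count}, and the pruning in Section~\ref{sec:main}. From Liu and Sawhney we take the biased random subset and the treatment of the major arc. Both \cite{Blo} and \cite{LS} split $n/q$ into its small and large prime factors, at a threshold depending only on $N$. Our threshold depends on $n/q$, in the spirit of Erd\H{o}s's work on divisor sums \cite{Erd}. Real frequencies are used by Korsky \cite{Kor} for an approximate version of the problem.

\subsection{Proof outline}
Take a random subset of $A$ whose reciprocal sum has mean $1$. The characteristic function of this sum is small at $t$ when $\sum_{n\in A}\|t/n\|^2$ is large. Three changes shorten the rest of the argument.

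First, we choose the common multiple at the outset. It is the integer $x$ near $t$ whose prime power divisors have the largest reciprocal sum. Any other integer near $t$ gets at most about half of the total, so its relevant divisors have reciprocal sum at most $(\log N)^{1/2+o(1)}$. No two prime powers ever need to be compared.

Second, we bound directly the multiples $n=qm$ of a prime power $q\nmid x$ for which $\|t/n\|\le m^{-2/5}$. The multiple of such an $n$ nearest to $t$ is not $x$, and it is determined by $q$ and the large prime factors of $m$. Since ``large'' is measured against $m$, summing over these factors costs only $(\log\log N)^2$; the corresponding sum in \cite{LS} costs about $(\log N)^{1/5}$. This is Lemma~\ref{lem:key}. It consists of two Euler products, and it replaces both uses of the sieve and the selection of scales.

Third, we integrate over real $t$. This detects that the sum equals $1$, and not only that it is an integer, so no concentration inequality is needed.

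\subsection{Notation}
Throughout, $N$ is a real number exceeding a large absolute constant, and
\[L=\log N,\qquad \ell=\log\log N.\]
All implied constants are absolute. We put $e(\theta)=e^{2\pi i\theta}$ and write $\|\theta\|$ for the distance from $\theta$ to $\mb Z$. The letter $p$ denotes a prime, while $q$ and $r$ denote prime powers. \emph{We count $1$ as a prime power.} Thus $n$ has $\Omega(n)+1$ prime power divisors, where $\Omega$ counts prime factors with multiplicity.

As in \cite{LS}, for a finite set $A$ of positive integers we write $R(A)=\sum_{n\in A}1/n$ and $A_q=\{n\in A:q\mid n\}$, and $\mc Q_A$ is the set of $q$ with $A_q\neq\emptyset$.

\section{Various preliminaries}\label{sec:prelim}

\subsection{Number theoretic preliminaries}
The only result we quote is the following; see \cite[Theorem~2.7]{MV}.

\begin{theorem}[Mertens]\label{thm:mertens}
For $z\ge2$,
\[\sum_{q\le z}\frac1q=\log\log z+O(1)\qquad\text{and}\qquad\prod_{p\le z}\Big(1-\frac1p\Big)^{-1}\asymp\log z.\]
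\end{theorem}

It follows that, for an absolute constant $C_0$,
\begin{equation}\label{eq:few}
R(\mc S)\le\log\ell+C_0\quad\text{for every set $\mc S$ of at most $L^3$ prime powers,}
\end{equation}
since the members of $\mc S$ exceeding $L^3$ contribute at most $1$. This applies to the prime power divisors of a positive integer up to $N$, of which there are at most $2L$.

Call an integer $n\in[N^{0.95},N]$ \emph{typical} if $\Omega(n)\le4\ell$ and $n/q\ge L^{20}$ for every $q\mid n$.

\begin{lemma}\label{lem:typical}
The integers in $[N^{0.95},N]$ which are not typical have reciprocal sum $O(\ell^2)$.
\end{lemma}
\begin{proof}
Since $4\log(3/2)>1.6$, those with $\Omega(n)>4\ell$ contribute at most
\[\sum_{n\le N}\frac{(3/2)^{\Omega(n)-4\ell}}{n}\le L^{-1.6}\prod_{p\le N}\Big(1-\frac{3}{2p}\Big)^{-1}\ll L^{-0.1}.\]
The others contribute at most $\sum_{q\le N}\sum_{m<L^{20}}1/(qm)\ll\ell^2$.
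\end{proof}

\subsection{Remaining preliminaries}
We also need two standard estimates for the characteristic function of a centered Bernoulli variable.

\begin{fact}\label{fact:f}
Let $0\le\tau\le1/2$ and $f(\theta)=(1-\tau)e(-\tau\theta)+\tau e((1-\tau)\theta)$. For real $\theta$,
\[f(\theta)=1-2\pi^2\tau(1-\tau)\theta^2+O(|\theta|^3)\qquad\text{and}\qquad|f(\theta)|\le\exp(-\tau\|\theta\|^2).\]
\end{fact}
\begin{proof}
The first estimate is Taylor's theorem. The second follows from $|f(\theta)|^2=1-4\tau(1-\tau)\sin^2(\pi\theta)$ and $|\sin(\pi\theta)|\ge2\|\theta\|$.
\end{proof}

\section{Proof of main proposition}\label{sec:prop}
In this section $A$ is a nonempty set of typical integers. For $x\in\mb Z$ and $t\in\mb R$ define
\[w(x)=\sum_{q\in\mc Q_A,\ q\mid x}\frac1q,\qquad b(x)=|\{q\in\mc Q_A:q\nmid x\}|,\qquad E(t)=\sum_{n\in A}\|t/n\|^2.\]
We call $w(x)$ the \emph{weight} of $x$. Once $t$ is fixed, $x_k$ denotes a multiple of the positive integer $k$ nearest to $t$. Thus $|t-x_k|=k\|t/k\|$, and for $n\in A$ the integer $x_n$ lies in
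\[I_t=[t-N/2,\,t+N/2].\]

The first lemma says that few elements of $A_q$ divide an integer of small weight close to $t$.

\begin{lemma}\label{lem:key}
There is an absolute constant $C_1$ with the following property. Let $t,V\in\mb R$ and $q\in\mc Q_A$, and let
\[G=\{n\in A_q:\ \|t/n\|\le(q/n)^{2/5}\text{ and }w(x_n)\le V\}.\]
Then $qR(G)\le C_1e^V\ell^2$.
\end{lemma}
\begin{proof}
For $n\in G$ write $n=qm$ and $m=sd$, where $s$ is the product, with multiplicity, of the prime factors of $m$ which are at most $m^{1/(12\ell)}$. Since $\Omega(m)\le4\ell$ we have $s\le m^{1/3}$. Since $m\ge L^{20}$ is large, this gives $d\ge m^{2/3}>2m^{3/5}$. Hence
\[|t-x_n|\le qm^{3/5}<qd/2.\]
As $x_n$ is a multiple of $qd$, we conclude that $x_n=x_{qd}$.

Fix a value of $d$ which occurs, so that $w(x_{qd})\le V$. Each $s$ occurring with $d$ divides both $x_{qd}$ and an element of $A$. The sum of $1/s$ over these $s$ is therefore at most
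\[\prod_{r\in\mc Q_A,\ r\mid x_{qd}}\Big(1+\frac1r\Big)\le e^{w(x_{qd})}\le e^V.\]

It remains to sum $1/d$. We have $d>1$, and the least prime factor $p$ of $d$ satisfies $p^{12\ell}>m\ge d$. So all prime factors $p'$ of $d$ lie in $[p,p^{12\ell}]$, and Theorem~\ref{thm:mertens} gives
\[qR(G)\le e^V\sum_d\frac1d\le e^V\sum_{p\le N}\frac1p\prod_{p\le p'\le p^{12\ell}}\Big(1-\frac1{p'}\Big)^{-1}\ll e^V\ell^2.\qedhere\]
\end{proof}

This gives a lower bound for $E(t)$ when at most one integer near $t$ has large weight.

\begin{lemma}\label{lem:energy}
Let $t,V\in\mb R$ and $x\in\mb Z$. Suppose that $qR(A_q)\ge C_1e^V\ell^2+1$ for all $q\in\mc Q_A$, and that every integer in $I_t$ other than $x$ has weight at most $V$. Then $E(t)\ge L^3b(x)$. If $|t-x|>N^{3/5}$, then also $E(t)\ge L^3$.
\end{lemma}
\begin{proof}
Consider $q\in\mc Q_A$ such that either $q\nmid x$, or $q=1$ and $|t-x|>N^{3/5}$. If $n\in A_q$ and $\|t/n\|\le(q/n)^{2/5}$, then $x_n\ne x$. Indeed, $q\mid x_n$ in the first case, and $|t-x_n|\le n^{3/5}$ in the second. So every such $n$ lies in the set $G$ of Lemma~\ref{lem:key}. Each $n\in A_q\setminus G$ therefore satisfies
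\[\|t/n\|^2>(n/q)^{1/5}\cdot\frac qn\ge L^4\cdot\frac qn.\]
Since $qR(A_q\setminus G)\ge1$, we obtain $\sum_{n\in A_q}\|t/n\|^2\ge L^4$. Now sum over the prime powers $q$ under consideration. Each $n\in A$ is counted at most $4\ell+1\le L$ times, and both claims follow.
\end{proof}

\begin{proposition}\label{prop:main}
Let $A$ be a nonempty set of typical integers with $qR(A_q)\ge L^{1/2}\ell^3$ for all $q\in\mc Q_A$. Then $R(B)=1$ for some $B\subseteq A$.
\end{proposition}
\begin{proof}
The case $q=1$ gives $R(A)\ge2$, and $A\subseteq[N^{0.95},N]$ gives $R(A)\le L$. Form $B$ by keeping each element of $A$ independently with probability $\tau=1/R(A)$. With $f$ as in Fact~\ref{fact:f},
\begin{equation}\label{eq:phi}
\phi(t):=\mb E\,e\big(t(R(B)-1)\big)=\prod_{n\in A}f(t/n),\qquad\text{so that}\qquad|\phi(t)|\le e^{-E(t)/L}.
\end{equation}
Let $Q\ge N^{0.95}$ be the least common multiple of $A$. Since $Q(R(B)-1)$ is an integer,
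\begin{equation}\label{eq:inv}
Q\cdot\mb P[R(B)=1]=\int_{-Q/2}^{Q/2}\phi(t)\,dt.
\end{equation}

\textbf{Major arc:} Let $|t|\le N^{3/5}$. By Fact~\ref{fact:f} the argument of $f(t/n)$ is $O(|t/n|^3)$, and
\[\sum_{n\in A}|t/n|^3\ll N^{9/5}\cdot N^{-1.9}=o(1).\]
Hence $\operatorname{Re}\phi(t)\ge0$. For $|t|\le1$ we have $\phi(t)=\prod_{n\in A}(1+O(n^{-2}))=1+o(1)$. So the range $|t|\le N^{3/5}$ contributes at least $1$ to the real part of \eqref{eq:inv}.

\textbf{Minor arcs, pointwise bound:} Let $N^{3/5}<|t|\le Q/2$, and let $x$ be an integer of greatest weight in $I_t$. Let $y$ be any other integer in $I_t$. A prime power dividing both $x$ and $y$ divides $x-y$, so Theorem~\ref{thm:mertens} and \eqref{eq:few} give
\[2w(y)\le w(x)+w(y)\le R(\mc Q_A)+w(x-y)\le\ell+\log\ell+O(1).\]
Thus Lemma~\ref{lem:energy} applies, with $e^V\asymp(L\ell)^{1/2}$. If $b(x)=0$ then $Q\mid x$, and so $|t-x|\ge|t|>N^{3/5}$. In every case, then, $E(t)\ge L^3\max(1,b(x))$, and \eqref{eq:phi} yields
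\begin{equation}\label{eq:point}
|\phi(t)|\le N^{-2-2b(x)}.
\end{equation}

\textbf{Minor arcs, summation:} Fix $\mc S\subseteq\mc Q_A$. If $\{q\in\mc Q_A:q\nmid x\}=\mc S$, then $x$ is a multiple of $\operatorname{lcm}(\mc Q_A\setminus\mc S)$, which is a divisor of $Q$ of size at least $Q/N^{|\mc S|}$. This leaves at most $N^{|\mc S|}$ choices for $x$ modulo $Q$. Therefore
\begin{equation}\label{eq:count}
\sum_{x\bmod Q}N^{-2b(x)}\le\sum_{\mc S\subseteq\mc Q_A}N^{-|\mc S|}\le(1+1/N)^N<3.
\end{equation}
The $t\in[-Q/2,Q/2]$ within $N/2$ of a given residue class modulo $Q$ form a set of measure at most $N$. By \eqref{eq:point} and \eqref{eq:count}, the integral of $|\phi|$ over $N^{3/5}<|t|\le Q/2$ is at most $3/N$. Hence \eqref{eq:inv} is positive.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
It remains to prune the given set so that Proposition~\ref{prop:main} applies.

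\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $A\subseteq[1,N]$ has no subset with reciprocal sum $1$, and let $A'$ be the set of its typical elements. As long as some $q\in\mc Q_{A'}$ has $qR(A'_q)<L^{1/2}\ell^3$, delete all multiples of $q$ from $A'$. By Proposition~\ref{prop:main}, this process stops only when $A'$ is empty. No $q$ is used twice, so the typical elements of $A$ have reciprocal sum at most $L^{1/2}\ell^3\sum_{q\le N}1/q$. Together with Lemma~\ref{lem:typical}, this gives
\[R(A\cap[N^{0.95},N])\ll L^{1/2}\ell^4.\]
Apply this bound with $N_j=N^{0.95^j}$ in place of $N$ and $A\cap[1,N_j]$ in place of $A$, for $j=0,1,2,\dots$. After $O(\ell)$ steps $N_j$ falls below an absolute constant, and summing gives $R(A)\ll L^{1/2}\ell^5$.
\end{proof}

\section{Proof of Theorem~\ref{thm:loglog}}\label{sec:loglog}
The factor $L^{1/2}$ arose because two integers near $t$ might share the prime powers equally. To remove it we pass to a minimal subset, which cannot be split in this way. This device is familiar from the construction of expanding subgraphs, as in \cite{KS}.

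\begin{proof}[Proof of Theorem~\ref{thm:loglog}]
Put $v=\log\ell+C_0$ and $\eta=C_1e^{2v}\ell^2+1\ll\ell^4$. We will show that every nonempty set $A$ of typical integers with
\begin{equation}\label{eq:dense}
R(A)\ge\eta R(\mc Q_A)^2
\end{equation}
has a subset with reciprocal sum $1$. The right side of \eqref{eq:dense} is $O(\ell^6)$, so the theorem then follows from Lemma~\ref{lem:typical} on summing over $O(\ell)$ intervals as in Section~\ref{sec:main}.

We may assume that $A$ is minimal under inclusion, so that
\begin{equation}\label{eq:minimal}
R(A')\le\eta R(\mc Q_{A'})^2\quad\text{for all }A'\subsetneq A.
\end{equation}
Write $u=R(\mc Q_A)$, so that $1\le u\ll\ell$. For $q\in\mc Q_A$, taking $A'=A\setminus A_q$ gives
\[R(A_q)\ge\eta u^2-\eta(u-1/q)^2\ge\eta/q.\]
Thus $A$ satisfies the hypothesis of Lemma~\ref{lem:energy} with $V=2v$. Call an integer \emph{heavy} if its weight exceeds $2v$.

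Define $B$, $\phi$ and $Q$ as in the proof of Proposition~\ref{prop:main}. The major arc again contributes at least $1$ to the real part of \eqref{eq:inv}. If $N^{3/5}<|t|\le Q/2$ and $I_t$ contains at most one heavy integer, then \eqref{eq:point} holds as before, so the integral of $|\phi|$ over these $t$ is at most $3/N$. Let $\mc T\subseteq\mb R/Q\mb Z$ be the set of $t$ for which $I_t$ contains at least two heavy integers; note that $w$, $b$, $E$ and $\phi$ all have period $Q$. It suffices to prove that $\int_{\mc T}|\phi|=o(1)$.

\textbf{A lower bound for $E$ on $\mc T$:} Let $t\in\mc T$, and let $y_1,\dots,y_k$ be distinct heavy integers in $I_t$, where $2\le k\le L$. Let $\mc C$ be the set of $q\in\mc Q_A$ dividing at least two of them, and put $c=R(\mc C)$. Every member of $\mc C$ divides some difference $y_i-y_j\ne0$, so $|\mc C|\le2L\binom k2\le L^3$. As $1\in\mc C$, \eqref{eq:few} gives $1\le c\le v$. Let $a_i$ be the reciprocal sum of the $q\in\mc Q_A\setminus\mc C$ dividing $y_i$. Then
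\[2v<w(y_i)\le c+a_i\qquad\text{and}\qquad c+\sum_ia_i\le u.\]
In particular $a_i\ge c\ge1$, and so $k\le u\ll\ell$. Hence $I_t$ cannot contain $\lfloor L\rfloor$ heavy integers, and we may take $y_1,\dots,y_k$ to be all of them. Now
\[u^2-\sum_iw(y_i)^2\ge\Big(c+\sum_ia_i\Big)^2-\sum_i(c+a_i)^2=2\sum_{i<j}a_ia_j-(k-1)c^2\ge(k-1)^2c^2\ge1.\]
Since $w(y_i)<u$, the divisors of $y_i$ in $A$ form a proper subset of $A$. By \eqref{eq:minimal} their reciprocal sum is at most $\eta w(y_i)^2$. So the $n\in A$ with $x_n$ heavy have reciprocal sum at most $\eta(u^2-1)\le R(A)-\eta$. By Lemma~\ref{lem:key} with $q=1$, the $n\in A$ with $x_n$ not heavy and $\|t/n\|\le n^{-2/5}$ have reciprocal sum at most $\eta-1$. The remaining $n$ have reciprocal sum at least $1$, and each satisfies $\|t/n\|^2>n^{1/5}/n\ge N^{0.19}/n$. Therefore
\begin{equation}\label{eq:large}
E(t)\ge N^{0.19}\quad\text{for all }t\in\mc T.
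\end{equation}

\textbf{Integrating over $\mc T$:} Let $Q_0$ be the least common multiple of the $q\in\mc Q_A$ with $q\le N^{0.1}$. Then $Q_0\mid Q$ and $Q_0\le\exp(LN^{0.1})$. If $h$ is a multiple of $Q_0$ and $y\ne h$ is an integer in $I_h$, then
\[w(y)\le w(y-h)+\sum_{N^{0.1}<q\le N}\frac1q\le v+O(1)\le2v.\]
So Lemma~\ref{lem:energy}, with $t=x=h$, gives $E(h)\ge L^3b(h)$ for all multiples $h$ of $Q_0$.

Let $T$ be a nonempty intersection of $\mc T$ with a coset of the finite group $Q_0\mb Z/Q\mb Z$, and let $t^*$ minimize $E$ on $T$. For $t\in T$, the triangle inequality for $\|\cdot\|$ gives
\[L^3b(t-t^*)\le E(t-t^*)\le2E(t)+2E(t^*)\le4E(t).\]
Averaging with \eqref{eq:large}, we get $E(t)\ge\frac12N^{0.19}+\frac18L^3b(t-t^*)$. By \eqref{eq:phi} and \eqref{eq:count},
\[\sum_{t\in T}|\phi(t)|\le\exp(-N^{0.18})\sum_{t\in T}N^{-2b(t-t^*)}\le3\exp(-N^{0.18}).\]
The cosets are indexed by $[0,Q_0)$. Integrating over them gives $\int_{\mc T}|\phi|\le3Q_0\exp(-N^{0.18})=o(1)$, as required.
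\end{proof}

\end{document}
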